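\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\begin{center}
{\Large\bf On Boundary Regularity of Solutions to the Navier-Stokes Equations with the Normal Velocity in $L_{3,\infty}$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\noindent
{\bf Abstract } We study suitable weak solutions near a flat no-slip wall. If the normal velocity alone stays bounded in weak $L_3$, then the scaled energy of the whole velocity is bounded at every boundary point, and at each moment only finitely many boundary points are singular. If the normal velocity belongs to $L_{3,\infty}$ and one tangential component belongs to $L_3$ at a single moment, then no boundary point is singular at that moment. No smallness is assumed.

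\medskip\noindent
{\bf Mathematics subject classification}: 35Q30, 35B65, 76D05.

\noindent
{\bf Key Words}: Navier-Stokes equations, boundary regularity, one-component criteria, Type I singularities, backward uniqueness.

\section{Introduction}

Our aim is to show that, in the theorem on boundary regularity of $L_{3,\infty}$-solutions, only the normal component of the velocity has to be bounded uniformly in time. Let $B^+=\{|x|<1,\ x_3>0\}$, $\Gamma=\{|x|<1,\ x_3=0\}$, and $Q^+=B^+\times]-1,0[$. Seregin \cite{S} proved that a solution which vanishes on $\Gamma$ and belongs to $L_{3,\infty}(Q^+)=L_\infty(-1,0;L_3(B^+))$ is H\"older continuous up to $\Gamma$. The interior case is due to Escauriaza, Seregin, and \v Sver\'ak \cite{ESS}.

Seregin's theorem has been extended to curved boundaries \cite{MS}, to the Lorentz spaces $L^{3,q}$ with $q<\infty$ \cite{B}, and to bounds along a sequence of times \cite{BS,AB}. For solutions bounded in the weak Lebesgue space $L^{3,w}$, the number of singular points at each moment is finite, see \cite{CWY} and, near the boundary, \cite{S2}. All these results restrict the three components of the velocity. One-component criteria are known in the whole space, see \cite{CZ,CW,WWZ,GXZ}, but their norms become small on short time intervals, which the $L_{3,\infty}$-norm does not. Local one-component criteria such as those in \cite{KN} are accompanied by a scale-invariant bound on the whole solution.

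As in \cite{S}, we blow up the solution at a singular point and use backward uniqueness. The main difficulty is that our hypothesis says nothing about the size of the rescaled tangential velocity. We obtain a scale-invariant bound for it by working in very wide and thin boxes lying on the wall. The key point is Lemma \ref{virial}: a large, almost tangential flow cannot concentrate in such a box. A second difficulty is that the blow-up limit might have interior singular points. They are removed by an auxiliary statement, Proposition \ref{interior}.

We call $v,p$ a \emph{suitable weak solution in $Q^+$} if
\begin{equation}\label{class}
v\in L_{2,\infty}(Q^+)\cap W^{1,0}_2(Q^+)\cap W^{2,1}_{\frac98,\frac32}(Q^+),\qquad p\in W^{1,0}_{\frac98,\frac32}(Q^+),
\end{equation}
\[
\pa_tv+\dv v\otimes v-\De v=-\na p,\quad \dv v=0\quad\mbox{in }Q^+,\qquad v|_{x_3=0}=0,
\]
and, for a.a. $t$ and all smooth $\phi\ge0$ vanishing near $|x|=1$ and near $t=-1$,
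\begin{multline}\label{lei}
\int_{B^+}\phi|v|^2(x,t)\,dx+2\int_{-1}^t\!\int_{B^+}\phi|\na v|^2\\
\le\int_{-1}^t\!\int_{B^+}\Big[|v|^2(\pa_t\phi+\De\phi)+(|v|^2+2p)\,v\cdot\na\phi\Big].
\end{multline}
We take $v$ weakly continuous in $L_2(B^+)$ on $[-1,0]$. A point $z_0=(x_0,t_0)$ of $\Gamma\times]-1,0]$ is \emph{regular} if $v$ is H\"older continuous in a neighborhood of $z_0$ in $\overline{Q^+}$, and \emph{singular} otherwise. Our standing assumption is
\begin{equation}\label{M}
\esssup_{-1<t<0}\|v_3(\cdot,t)\|_{L^{3,w}(B^+)}\le M<\infty .
\end{equation}
The remaining notation is explained in Section 2.

\begin{theorem}\label{t1}
For every $M$ there is $\varepsilon(M)>0$ with the following property. Let $v,p$ be a suitable weak solution in $Q^+$ satisfying \eqref{M}, and let $z_0\in\Gamma\times]-1,0]$. If
\begin{equation}\label{trace}
\liminf_{r\to0}\frac1{r^2}\int_{B^+(x_0,r)}\big(|v_1(x,t_0)|+|v_3(x,t_0)|\big)\,dx<\varepsilon(M),
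\end{equation}
then $z_0$ is regular. In particular, if
\begin{equation}\label{simple}
v_3\in L_{3,\infty}(Q^+)\qquad\mbox{and}\qquad v_1(\cdot,t_0)\in L_3(B^+),
\end{equation}
then all points of $\Gamma\times\{t_0\}$ are regular.
\end{theorem}

The next theorem needs no information on the tangential velocity.

\begin{theorem}\label{t2}
Let $v,p$ be a suitable weak solution in $Q^+$ satisfying \eqref{M}. Then, for every $z_0\in\Gamma\times]-1,0]$,
\begin{equation}\label{typeI}
\limsup_{r\to0}\frac1r\Big[\sup_{t_0-r^2\le t\le t_0}\int_{B^+(x_0,r)}|v|^2dx+\int_{Q^+(z_0,r)}|\na v|^2dz\Big]\le c(M).
\end{equation}
Moreover, each set $\Gamma\times\{t_0\}$ contains at most $c(M)$ singular points.
\end{theorem}

The hypotheses of \cite[Theorem 1.1]{S} imply the local energy inequality, see \cite[Section 3]{S}, and they imply \eqref{simple} for every $t_0$. So that theorem follows from Theorem \ref{t1} and the interior result of \cite{ESS}. In \eqref{simple}, $L_3$ may be replaced by $L^{3,q}$ with $3\le q<\infty$, and $v_1$ by the component in any fixed tangential direction.

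One would like to remove the condition on $v_1(\cdot,t_0)$ from \eqref{simple}. We have not been able to do this. By our proof, it would suffice to exclude ancient solutions with bounded scaled energy whose final value is nonzero and parallel to the wall. We also do not treat interior points under assumption \eqref{M}.

\section{Estimates for the energy and the pressure in thin boxes}

We write $x=(x',x_3)$ and $v=(v',v_3)$. The ball with center $x_0$ and radius $r$ is $B(x_0,r)$, and its upper half is $B^+(x_0,r)$. Their products with $]t_0-r^2,t_0[$ are $Q(z_0,r)$ and $Q^+(z_0,r)$. Centers at the origin are omitted. The norms of $L_m(A)$ and of $L_{m,n}=L_n(L_m)$ are $\|\cdot\|_{m,A}$ and $\|\cdot\|_{m,n}$. The space $W^{1,0}_{m,n}$ consists of all $f$ with $f,\na f\in L_{m,n}$, and in $W^{2,1}_{m,n}$ we also require $\pa_tf,\na^2f\in L_{m,n}$. A repeated index is written once. Absolute constants are denoted by $c,c_1,c_2,\dots$, and other dependencies are shown in brackets. We often use the inequality $\|f\|_{m,A}\le c(m)|A|^{\frac1m-\frac13}\|f\|_{L^{3,w}}$, where $m<3$.

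In this section, $K\ge4$ and $r,\rho,\theta,N$ are integer powers of $2$. The box
\[
\Pi(r)=]-Kr,Kr[^2\times]0,r[
\]
consists of $4K^2$ cubes $\cC$ with side $r$. Let $\cF=|\pa_tv|+|\na^2v|+|\na p|$. Extending all integrands by zero outside $Q^+$, we put
\begin{align*}
E(r)&=\frac1r\sup_{-r^2\le t\le0}\int_{\Pi(r)}|v|^2dx+\frac1r\int_{-r^2}^0\int_{\Pi(r)}|\na v|^2dz,\\
P(r)&=\frac1r\Big(\int_{-r^2}^0\sum_{\cC}\|\cF\|_{\frac98,\cC}^{\frac32}\,dt\Big)^{\frac23},\qquad Y(r)=\max\{E(r),P(r)/c_*\}.
\end{align*}
The absolute constant $c_*\ge1$ will be fixed below. These quantities are invariant under the Navier-Stokes scaling and do not decrease as $K$ grows. Moreover,
\begin{equation}\label{trivial}
Y(r)\le N_0/r,
\end{equation}
where $N_0$ depends only on the norms in \eqref{class}.

\begin{pro}\label{boxes}
Assume \eqref{M}. There is $K_0(M)$ such that, for every $K\ge K_0$, one can find $r_0(K,M,N_0)>0$ with
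\[
Y(r)\le K^{\frac34}\qquad\mbox{for all }r\le r_0.
\]
\end{pro}

We need three lemmas. The first is a version of the pressure decay estimate used in \cite{S}, summed over the cubes of the box.

\begin{lemma}\label{pressure}
If $\Pi(r)\times]-r^2,0[\subset Q^+$ and $\theta\le1/16$, then
\[
P(\theta r)\le c\,\theta^{\frac16}\big(P(r)+K^{\frac13}E^{\frac12}(r)\big)+c\,\theta^{-1}E(r).
\]
\end{lemma}

\textsc{Proof} By scaling, let $r=1$. Let $x_j$ run over the points of $\frac18\mathbb Z^2\times\{0\}$ with $|x_j|\le K/2$, and put $Q_j(a)=Q^+((x_j,0),a)$. Each cube of $\Pi(\theta)$ lies in some $B^+(x_j,1/4)$. With $f=-v\cdot\na v$ and $d_j=\|\na v\|^2_{2,Q_j(1)}$, the multiplicative inequality gives
\[
\|f\|_{\frac98,\frac32,Q_j(1)}^{\frac32}\le cE^{\frac12}(1)\,d_j .
\]
We also have $\sum d_j\le cE(1)$ and $\sum d_j^{3/4}\le cK^{1/2}E^{3/4}(1)$.

For each $j$, write $v=v^1+v^2$ and $p=p^1+p^2$. Here $v^1,p^1$ solve the Stokes problem with force $f$ and zero initial and boundary data in a fixed smooth domain between $B^+(x_j,1/2)$ and $B^+(x_j,1)$. Let $\cF^1,\cF^2$ be the corresponding functions $\cF$. The coercive estimate \cite{GS} and the local estimate for the homogeneous Stokes system \cite[Theorem 2.3]{SSh} give
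\begin{align*}
\|\cF^1\|_{\frac98,\frac32,Q_j(1/2)}&\le c\|f\|_{\frac98,\frac32,Q_j(1)},\\
\|\cF^2\|_{18,\frac32,Q_j(1/4)}&\le c\big(\|f\|_{\frac98,\frac32,Q_j(1)}+\|\na p\|_{\frac98,\frac32,Q_j(1)}+d_j^{\frac12}\big).
\end{align*}
The half ball $B_j=B^+(x_j,1/4)$ contains at most $c\theta^{-2}$ cubes of $\Pi(\theta)$. Summing over them, we have
\[
\sum\|\cF^1\|_{\frac98,\cC}^{\frac32}\le\|\cF^1\|_{\frac98,B_j}^{\frac32},\qquad
\sum\|\cF^2\|_{\frac98,\cC}^{\frac32}\le c\,\theta^{-2+\frac{15}4}\|\cF^2\|_{18,B_j}^{\frac32}.
\]
Now integrate in $t$, sum in $j$, raise to the power $2/3$, and divide by $\theta$. Lemma \ref{pressure} is proved.

\medskip
In the next two lemmas, \eqref{M} holds and
\begin{equation}\label{range}
K^{\frac34}\le\La\le K^{\frac54}.
\end{equation}
The symbol $o(1)$ denotes a quantity which depends only on $K$ and $M$ and tends to zero as $K\to\infty$.

Weighted identities in which the kinetic energy enters with a definite sign were used by Seregin and \v Sver\'ak \cite{SSv} to exploit one-sided bounds on the pressure. We use a tangential identity of this kind. The no-slip condition takes the place of a bound on the pressure.

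\begin{lemma}\label{virial}
If $\Pi(2r)\times]-4r^2,0[\subset Q^+$ and $Y(2r)\le\La$, then
\[
r^{-\frac73}\int_{-r^2}^0\int_{\Pi(r)}|v|^{\frac83}dz\le o(1)\La^{\frac43}.
\]
\end{lemma}

\textsc{Proof} Let $r=1$ and $0<\de<1/4$. Take a radial function $\psi\in C_0^\infty(\R^2)$, supported in a disc of radius $c/\de$, such that $\na^2\psi=\mathbb I$ in the unit disc and $-\de\mathbb I\le\na^2\psi\le\mathbb I$ everywhere. For this, let its radial derivative equal $|x'|$ for $|x'|\le1$, stay nonnegative, and return to zero with slope between $-\de$ and $1$. Take also $\chi\in C_0^\infty(0,2)$ with
\[
|\chi'|\le c/\de\ \mbox{ on }]0,\de[,\qquad 0\le\chi'\le2\ \mbox{ on }]\de,2[,\qquad \chi'\ge1\ \mbox{ on }]2\de,1[.
\]
Given a cube $\cC$ of $\Pi(1)$, move the center of $\psi$ to the center of the base of $\cC$ and put
\[
\varphi=\big(\chi'(x_3)\na\psi(x'),\,-\chi(x_3)\De\psi(x')\big).
\]
This field is solenoidal, and it is supported in $\Pi(2)$ if $K\ge c/\de$. Since $\dv v=0$,
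\[
I_\cC(t):=\int v\cdot\varphi\,dx=-\int v_3\,(\chi''\psi+\chi\De\psi)\,dx,\qquad |I_\cC|\le c(\de)M .
\]
The field $\De\varphi$ is a sum of two fields of the same form, so $|\int v\cdot\De\varphi|\le c(\de)M$ as well. By the equations,
\[
I_\cC'=\int v\otimes v:\na\varphi\,dx+\int v\cdot\De\varphi\,dx.
\]
The part of the first integral which does not contain $v_3$ is
\[
\int\chi'\,v'\otimes v':\na^2\psi\ge\int_\cC|v'|^2-2\de\int_{\Pi(2)}|v|^2-\frac c\de\int_{\Pi(2)\cap\{x_3<2\de\}}|v|^2 .
\]
Since $v=0$ on the wall, the Poincar\'e inequality in $x_3$ bounds the last two terms by $c\de\|\na v\|^2_{2,\Pi(2)}$. Hence
\begin{equation}\label{key}
\int_\cC|v|^2dx\le I_\cC'+f,\qquad f=c\de\|\na v\|^2_{2,\Pi(2)}+c(\de)M\big(1+\|v\|_{2,\Pi(2)}\big).
\end{equation}

The cube on which $v$ is largest may change with time, so we use \eqref{key} on short intervals. Put $m(t)=\max_\cC\|v\|_{1,\cC}$ and $\beta(t)=\max_\cC\|\pa_tv\|_{1,\cC}$. Then $\int_{-1}^0\beta\le c\La$. Divide $]-1,0[$ into $n=\lceil\La^{3/4}\rceil$ equal intervals $J$. The oscillation of $\|v\|_{1,\cC}$ on $J$ is at most $\int_J\beta$, and its mean square is estimated by \eqref{key}. Thus
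\[
\sup_Jm\le\int_J\beta+\Big(c(\de)Mn+n\int_Jf\Big)^{\frac12}.
\]
Averaging over $J$, we find, for $K\ge c(\de,M)$,
\[
\int_{-1}^0m\,dt\le\frac{c\La}n+\Big(c(\de)Mn+\int_{-1}^0f\Big)^{\frac12}\le c(\de\La)^{\frac12}.
\]
So $m\le\de^{1/4}\La^{1/2}$ outside a set of times of measure at most $c\de^{1/4}$. Outside this set we use
\[
\int_{\Pi(1)}|v|^{\frac83}\le\sum_\cC\|v\|_{1,\cC}^{\frac23}\|v\|_{6,\cC}^2\le c\,m^{\frac23}\|\na v\|^2_{2,\Pi(1)}.
\]
On this set we use $\int_{\Pi(1)}|v|^{8/3}\le c\|v\|_{2,\Pi(1)}^{5/3}\|\na v\|_{2,\Pi(1)}$. The integral in the lemma is therefore at most $c(\de^{1/6}+\de^{1/8})\La^{4/3}$. Since $\de$ is arbitrary, Lemma \ref{virial} is proved.

\medskip
The third lemma gives decay of the energy. Testing \eqref{lei} with a one-dimensional backward heat kernel is an idea from \cite{CW,WWZ}. At the wall, a more singular weight can be used.

\begin{lemma}\label{energy}
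Let $\theta$ be any sufficiently small absolute constant. There are $K_0(M)$ and $r_*(M)>0$ with the following property. If $K\ge K_0$, $Kr\le r_*$, and $Y(\rho)\le\La$ for $r\le\rho\le4Kr$, then $E(\theta r)\le\La/2$.
\end{lemma}

\textsc{Proof} Rescale so that $r=1$. The number $r_*$ only serves to keep the sets used below inside the domain of the solution. Put
\[
\phi=\chi(x')\eta(x_3)\xi(t)\,\frac1s\,e^{-x_3^2/4s},\qquad s=\theta^2-t .
\]
The cut-off functions equal $1$ for $|x'|\le K/2$, $x_3\le1/2$, and $t\ge-1/2$, respectively. They vanish for $|x'|\ge K$, $x_3\ge1$, and $t\le-1$. We require $|\na^j\chi|\le cK^{-j}$ and $\eta'\le0$. If $K\ge1/\theta$, then $\pa_t\phi+\De\phi\le\phi/(2s)+c$. The boundary condition gives
\[
0\le\int\Big|\pa_3v-\frac v{x_3}\Big|^2\phi=\int|\pa_3v|^2\phi+\int|v|^2\frac{\pa_3\phi}{x_3}\le\int|\pa_3v|^2\phi-\int\frac{\phi}{2s}|v|^2 .
\]
Since $\phi\ge(c\theta^2)^{-1}$ in $\Pi(\theta)\times]-\theta^2,0[$, inequality \eqref{lei} yields
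\begin{equation}\label{decay}
E(\theta)\le c\,\theta(\La+\mathcal I),\qquad \mathcal I=\int_{-1}^0\Big|\int(|v|^2+2p)\,g\,dx\Big|dt,\qquad g=v\cdot\na\phi .
\end{equation}
This constant $c$ does not depend on $\theta$ or $c_*$. Fix $\theta$ with $c\theta\le1/4$. It remains to show that $\mathcal I\le\La$.

Let $\cM(t)=1+\|g(\cdot,t)\|_{L^{3,w}}$. Then $\cM\le c(1+M+K^{-1}\|v\|_{3,\Pi(1)})$, and so
\begin{equation}\label{cM}
\int_{-1}^0\cM^3dt\le c(M).
\end{equation}
Let $h$ solve $\De h=g$ in $\R^3_+$, with $\pa_3h=0$ on the wall, by means of the Newtonian potential of the even extension of $g$. We claim that
\begin{gather}
\|\na^2h\|_{L^{3,w}}\le c\cM,\qquad |\na^2h(x)|\le c\cM x_3^{-\frac53}\quad\mbox{for }x_3\ge2,\label{h1}\\
|h|+K|\na h|\le c\La^{\frac12}K^{-1}\quad\mbox{for }|x|\ge2K,\label{h2}\\
\|\na h\|_{W^1_m(\R^2\times]0,1[)}\le c\|g\|_m\le cK^{\frac1{27}}\cM,\qquad m=\tfrac{54}{19}.\label{h3}
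\end{gather}
Indeed, \eqref{h1} follows from the Calder\'on-Zygmund theorem and from the bound $\int_{B(x,\rho)}|g|\le c\cM\rho^{4/3}$, valid because $g$ is supported in $x_3\le1$. For \eqref{h2}, use $g=\dv(\phi v)$ and $\|\phi v\|_1\le cK\La^{1/2}$. Finally, the Fourier transform in $x'$ shows that $\na h(\cdot,x_3)$ is an integral in $y_3$ of Poisson integrals of $g(\cdot,y_3)$ and of their Riesz transforms. Together with the Calder\'on-Zygmund theorem, this gives \eqref{h3}.

Let $H=\zeta h$, where $\zeta$ is a standard radial cut-off function which equals $1$ in $B(2K)$ and is supported in $B(4K)$. Then $\pa_3H=0$ on the wall. By \eqref{h2}, the last bound in \eqref{h3} also holds for $\na H$, and
\begin{equation}\label{h4}
|\na^2H-\zeta\na^2h|+|\De H-g|\le c\La^{\frac12}K^{-3}.
\end{equation}
Multiply the equations by $\na H$ and integrate in $x$. The term with $\pa_tv$ vanishes, and $-\De v=\curl\curl v$ leaves only a boundary integral. Hence, for a.a. $t$,
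\[
\Big|\int p\,\De H\,dx\Big|\le\int|v|^2|\na^2H|\,dx+c\int_{x_3=0}|\na v||\na H|\,dx'.
\]
The function $\De H-g$ has zero mean. Therefore $\mathcal I\le c(\mathcal I_1+\mathcal I_2+\mathcal I_3)$, where
\begin{align*}
\mathcal I_1&=\La^{\frac12}K^{-3}\int_{-1}^0\int_{B^+(4K)}\big(|p-[p]|+|v|^2\big),\\
\mathcal I_2&=\int_{-1}^0\int_{x_3=0}|\na v||\na H|,\qquad
\mathcal I_3=\int_{-1}^0\int_{B^+(4K)}|v|^2|\na^2h|,
\end{align*}
and $[p]$ is the mean of $p$ over $B^+(4K)$.

By the Poincar\'e inequality, the bound $Y(4K)\le\La$, and \eqref{range},
\[
\mathcal I_1\le c\La^{\frac12}K^{-3}\big(K^{\frac43}\cdot K\La+K\La\big)\le c\La^{\frac32}K^{-\frac23}\le cK^{-\frac1{24}}\La .
\]

To estimate $\mathcal I_2$, consider the unit cubes $\cC\subset\Pi(4)$ of the integer grid whose bases $\cC'$ lie on the wall. The trace inequalities give
\[
\|\na v\|_{\frac98,\cC'}\le c\|\na v\|_{2,\cC}^{\frac19}\,b_\cC^{\frac89},\qquad\|\na H\|_{9,\cC'}\le c\|\na H\|_{W^1_m(\cC)},
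\]
where $b_\cC=\|\na v\|_{2,\cC}+\|\cF\|_{\frac98,\cC}$. Since $Y(4)\le\La$, we have
\[
\Big(\int_{-1}^0\sum_\cC b_\cC^{\frac32}dt\Big)^{\frac23}\le c(K^{\frac13}\La^{\frac12}+\La)\le c\La .
\]
Apply H\"older's inequality in $(\cC,t)$ with exponents $18$, $27/16$, and $54/19$. By \eqref{cM},
\[
\mathcal I_2\le c(M)\La^{\frac1{18}}\La^{\frac89}K^{\frac1{27}}\le c(M)K^{\frac1{27}-\frac1{24}}\La .
\]

Finally, split $\mathcal I_3$ at a height $N$, where $4\le N\le K$. In the layers $\rho/2<x_3<\rho$ above this height, use \eqref{h1} and $E(\rho)\le\La$. Below it, use H\"older's inequality in Lorentz spaces and $\|v\|_{L^{3,2}}\le c\|v\|_{8/3}^{4/9}\|v\|_{10/3}^{5/9}$. With $A=\Pi(N)\times]-1,0[$, this gives
\[
\mathcal I_3\le c(M)\Big(N^{-\frac23}\La+\|v\|_{\frac83,A}^{\frac89}\|v\|_{\frac{10}3,A}^{\frac{10}9}\Big).
\]
Choose $N=N(M)$ so that the first term contributes at most $\La/2$ to $\mathcal I$. We have $\|v\|^2_{10/3,A}\le c(N)\La$, so the second term is $o(1)\La$ by Lemma \ref{virial}. Thus $\mathcal I\le\La$ for $K\ge K_0(M)$. Lemma \ref{energy} is proved.

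\medskip
\textsc{Proof of Proposition \ref{boxes}} Choose first $\theta$ small and then $c_*$ large. Since $K^{1/3}\La^{1/2}\le\La$, Lemmas \ref{pressure} and \ref{energy} show that, under \eqref{range} and for $K\ge K_0$,
\begin{equation}\label{step}
Kr\le r_*,\quad Y(\rho)\le\La\ \mbox{ for }r\le\rho\le4Kr\quad\Longrightarrow\quad Y(\theta r)\le\La/2 .
\end{equation}
We may assume that $K_0\ge8$.

Suppose first that $K^{1/4}\ge N_0/(\theta r_*)$. By \eqref{trivial}, $Y(r)\le K^{5/4}$ for $r\ge\theta r_*/K$. By \eqref{step} and induction, this holds for all $r$. Next, if $Y(r)\le\La$ for all $r\le r_1$, then \eqref{step} gives $Y(r)\le\La/2$ for all $r\le\theta\min\{r_*,r_1/4\}/K$. After finitely many such steps we reach the bound $K^{3/4}$.

Smaller values of $K$ are treated by descent. If the proposition holds for $2K$, then for $K$ we have $Y(r)\le(2K)^{3/4}\le K^{5/4}$ when $r\le r_0(2K,M,N_0)$. The same halving argument then applies. Proposition \ref{boxes} is proved.

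\section{An interior regularity result for suitable weak solutions}

In this section, $u,q$ is a suitable weak solution in the interior sense. That is, $u$ belongs to the energy class, $q\in L_{3/2}$, and the equations and the local energy inequality hold in the sense of distributions. We take $u$ weakly continuous in time and put $\om=\curl u$. A point $z$ is regular if $u$ is bounded in some $Q(z,\varrho)$. We use three known facts.

\smallskip
(A) At each moment, including the last one, the singular set is closed and has zero one-dimensional Hausdorff measure. For a.a. moments it is empty. See \cite{CKN,LS}.

(B) There is an absolute $\varepsilon_0>0$ such that the conditions
\[
\frac1{\varrho^2}\int_{Q(z,\varrho)}|u|^3\le\varepsilon_0,\qquad\frac1\varrho\|u\|^2_{2,\infty,Q(z,\varrho)}\le Z
\]
imply $|\na^ju|\le c(j,Z)\varrho^{-1-j}$ in $Q(z,\varrho/8)$. For $j=0$, see \cite[Theorem 1.4]{K} and the earlier work \cite{W}. The derivatives are then estimated from the vorticity equation, as in Serrin's theory. By interpolation, both conditions hold with $Z=1$ if $\varrho^{-1}(\|u\|^2_{2,\infty}+\|u\|^2_{6,2})$ is small enough.

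(C) If $z_0$ is regular and all spatial derivatives of $\om$ vanish at $z_0$, then
\[
|\om(x,t)|\le C\exp\Big(-\frac{|x-x_0|^2}{C(t_0-t)}\Big)
\]
in some $Q(z_0,\varrho)$. Here $C$ and $\varrho$ depend only on the local bounds for $u$. Indeed, differentiating the vorticity equation shows that $\om$ vanishes at $z_0$ to infinite order. Since
\begin{equation}\label{vort}
|\pa_t\om-\De\om|\le|u||\na\om|+|\na u||\om|,
\end{equation}
the unique continuation estimate of \cite[Section 4]{ESS} applies.

\begin{pro}\label{interior}
Let $u,q$ be a suitable weak solution in $Q(\varrho)$ with $u(\cdot,0)=0$. Then all points of $B(\varrho)\times\{0\}$ are regular.
\end{pro}

The proof occupies the rest of the section. We follow the outer edge of the region where the vorticity is large. An energy estimate limits how fast this edge advances, and a Carleman estimate forces it to retreat farther than is possible. A finite speed of propagation for the enstrophy was established earlier by Tao \cite{T1}.

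Suppose that there is a singular point at $t=0$, and choose the origin at a different point close to it. By (A), the distances from the origin to nearby singular points form a closed null set. Hence, after scaling, the solution is defined in $B(4)\times]-T_0,0[$ and, for some $\sigma\in]0,1/4[$,
\begin{equation}\label{shell}
\begin{array}{c}
\mbox{some point $(x,0)$ with $|x|=1$ is singular,}\\
\mbox{all points $(x,0)$ with $1<|x|\le1+3\sigma$ are regular.}
\end{array}
\end{equation}
Put $R=1+2\sigma$. By (C) and interpolation, on each compact subset of this shell we have
\begin{equation}\label{gauss}
|\om|+|\na\om|\le e^{-\lambda/|t|}
\end{equation}
for some $\lambda>0$ and small $|t|$. Let $\lambda_0\le1$ be such a number for the set $R-\frac32\sigma\le|x|\le R+\sigma$, and put $\lambda_1=\lambda_0/32$.

The usual decomposition of the pressure into a singular integral and a harmonic function shows that
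\[
G(t)=\|u\|^2_{6,B(3)}+\|\na u\|^2_{2,B(3)}+\|q\|_{3,B(3)}
\]
is integrable. Let $\epsilon\in]0,1[$, to be fixed later. For small $T>0$, put
\[
\gamma=\frac1{\log(1/T)},\qquad\ell=\frac T{\epsilon\gamma},\qquad\mu(s,t)=\int_s^t\Big(G+\frac1\ell\Big)dt'.
\]
Note that $\mu(-T,0)\to0$ as $T\to0$. Below, ``small $T$'' means smaller than a number which may depend on the solution and on $\epsilon$. The constants $c,c_i$ remain absolute.

Let $J_r$ be convolution with a standard radial mollifier supported in $B(r)$. Put
\[
U=J_\ell u,\qquad w=u-U,\qquad\Omega=J_\ell\om,\qquad\zeta=e^{|x|/\ell}\eta(|x|),
\]
where the cut-off function $\eta$ equals $1$ on $[0,R]$ and vanishes beyond $R+\sigma/2$. For $-T<t<0$, the position $a(t)$ of the edge is defined by
\[
W(t)=1+\int\zeta^2\big(\ell^{-1}|w|^2+\ell|\Omega|^2\big)dx,\qquad a(t)=\frac\ell2\log W(t).
\]
Finally, let $\cR=|u|^2+|\na u|+|\na^2u|^{2/3}$.

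\begin{lemma}\label{front}
Let $T$ be small. After a change of $a$ on a null set, the following holds for $-T<s<t\le0$.

{\rm(i)} If $t<0$, then $a(t)\le a(s)+c_1\mu(s,t)$.

{\rm(ii)} If $t-s\ge\ell^2$ and $a(s)+c_1\mu(s,t)\le|x|\le R-\sigma$, then $(x,t)$ is regular and $\cR(x,t)\le c_1/(t-s)$.

Moreover, $a\to1$ uniformly on $]-T,-\ell^2]$ as $T\to0$.
\end{lemma}

\textsc{Proof} We have $f-J_rf=-\mathcal N_r*\De f$, where $\mathcal N_r$ is the difference between $1/(4\pi|x|)$ and its mollification. By the mean value theorem, $\mathcal N_r$ is supported in $\overline{B(r)}$. Also $|\na\mathcal N_r|\le c|x|^{-2}$. In particular,
\begin{equation}\label{bs}
u-J_ru=\curl(\mathcal N_r*\om).
\end{equation}

For the moment, rescale so that $\ell=1$. Since $\De(q+|u|^2/2)=-\dv(\om\times u)$, the Navier-Stokes equations give
\begin{gather*}
\pa_tw-\De w+u\cdot\na w+\na\pi=f,\qquad\pa_t\Omega=\De J_1\om-\curl J_1(\om\times u),\\
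\pi=\dv\mathcal N_1*(\om\times u)-\tfrac12w\cdot(u+U),\qquad f=J_1(\om\times u)-w\cdot\na U-\Omega\times U .
\end{gather*}
As $U$ is smooth in $x$, the local energy inequality for $u$ implies the local energy inequality for the first of these equations.

Put $X=W^{1/2}$ and $Z=\|\zeta\na w\|_2$. In the following estimates, $\zeta$ may be treated as if it were $e^{|x|}$. Indeed, by \eqref{gauss} and \eqref{bs}, every error caused by $\eta$ carries, in the original variables, a factor of at most $\ell^{-c}e^{2/\ell-\lambda_0/T}$. This factor tends to zero, and the errors are absorbed because $X\ge1$.

Since $\om=\curl w+\Omega$, we have $\|\zeta\om\|_2+\|\zeta w\|_3\le c(X+Z)$. We use Young's inequality for convolutions, the inclusion $\na\mathcal N_1\in L_{6/5}$, and the bounds
\[
\|\zeta\,\om\times u\|_{\frac32}\le\|u\|_6\|\zeta\om\|_2,\qquad|U|+|\na U|\le c\|u\|_6 .
\]
They show that
\[
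\|\zeta f\|_2+\|\zeta\pi\|_2+\|\zeta|u|w\|_2+\|\zeta\pa_t\Omega\|_2\le c(1+\|u\|_6)(X+Z).
\]
Hence $W'+2Z^2\le c(1+\|u\|_6)X(X+Z)$ in the sense of distributions. Absorbing $Z$ and returning to the original variables, we get
\begin{equation}\label{Wineq}
W'+\frac1{c\ell}\|\zeta\om\|_2^2\le\frac c\ell\Big(G+\frac1\ell\Big)W .
\end{equation}
This proves (i).

For (ii), write $\mu=\mu(s,t)$, $\varrho=\sqrt{t-s}$, and $r=L\mu$, where $L$ is a large absolute constant. Then $\ell\le\varrho\le\mu$. If $c_1\ge c+3L$, then \eqref{Wineq} implies
\[
\|w\|^2_{2,\infty}+\ell^2\|\Omega\|^2_{2,\infty}+\|\om\|^2_{2,2}\le c\ell e^{-2r/\ell}\qquad\mbox{on }B(x,2r)\times]s,t[.
\]
Use \eqref{bs} and the identity $u-J_ru=w-J_rw+\curl(\mathcal N_r*\Omega)$. On $B(x,r)\times]s,t[$ we obtain
\[
\|u-J_ru\|^2_{2,\infty}+\|u-J_ru\|^2_{6,2}\le c\ell(r/\ell)^2e^{-2r/\ell}\le c\varrho/L .
\]
At some moment of $]s,t[$ we have $G\le\mu/\varrho^2$, and there $|J_ru|\le c(G/r)^{1/2}\le cL^{-1/2}/\varrho$. By the equations,
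\[
\int_s^t|\pa_tJ_ru|\,dt'\le c\int_s^t\big(Gr^{-2}+G^{\frac12}r^{-\frac52}\big)dt'\le\frac c{L^2\varrho}.
\]
So $|J_ru|\le cL^{-1/2}/\varrho$ on the whole interval. For large $L$, (B) applies in $Q((x,t),\varrho)$ and gives (ii).

By (ii) and \eqref{shell}, $a(s)\ge1-c_1\mu(s,0)$ for $s\le-\ell^2$. On the other hand, for each $\de>0$, \eqref{gauss} and \eqref{bs} give $W\le\ell^{-2}e^{2(1+\de)/\ell}$ when $T$ is small. Lemma \ref{front} is proved.

\medskip
The next two lemmas rest on the standard Carleman identity. Let $\phi$ be smooth, and let $f$ have compact support in $x$ and vanish at both ends of the time interval. Put $V=e^\phi f$ and $S=-\De-\pa_t\phi-|\na\phi|^2$. Then
\[
e^\phi(\pa_t-\De)f=SV+(\pa_t+2\na\phi\cdot\na+\De\phi)V.
\]
Integrating the cross term by parts, we get
\begin{gather}
\int e^{2\phi}|\pa_tf-\De f|^2dz\ge\int\Big(|SV|^2+4\phi_{,ij}V_{,i}\cdot V_{,j}+\Psi|V|^2\Big)dz,\label{carl}\\
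\Psi=\pa_t^2\phi+4\na\phi\cdot\na\pa_t\phi+4\phi_{,ij}\phi_{,i}\phi_{,j}-\De^2\phi .\nonumber
\end{gather}
The first weight is of the type used in \cite{ESS,T2}.

\begin{lemma}\label{macro}
For every $\de>0$ and all sufficiently small $T$,
\[
\int_{-T}^0\int_{1+\de<|x|<R}e^{2\lambda_1(|x|-1)/T}\big(|\om|^2+|\na\om|^2\big)dz\le1 .
\]
\end{lemma}

\textsc{Proof} Let $b=1+\de/2$. For $b\le|x|\le R+\sigma$ and $-2T\le t\le0$, put
\[
\phi=\alpha(t)(|x|^2-b^2),\qquad\alpha(t)=2\lambda_1(t+2T)/T^2 .
\]
Then $\na^2\phi=2\alpha\mathbb I$ and $\Psi\ge32\alpha^3$. By \eqref{carl},
\[
\int e^{2\phi}\big(\alpha|\na f|^2+\alpha^3|f|^2\big)\le c\int e^{2\phi}|\pa_tf-\De f|^2 .
\]
Let $f$ be $\om$ multiplied by two cut-off functions. One rises from $0$ to $1$ as $\phi$ goes from $L$ to $L+1$. The other falls from $1$ to $0$ as $|x|$ goes from $R$ to $R+\sigma$. Note that $f(\cdot,0)=0$.

On the support of $f$, we have $\alpha\ge L/3$, and $\cR$ is bounded independently of $T$. So the terms coming from \eqref{vort} are absorbed if $L$ is large, with $L$ independent of $T$. Since $\phi\le3\lambda_0/(8T)$, \eqref{gauss} controls the error from the outer cut-off function. The total cut-off error is $O(T^{-4})$. Finally, $\phi\ge2\lambda_1(|x|-1)/T$ on the set in the lemma, and the spare factor $e^{2\lambda_1\de/T}$ absorbs this error. Lemma \ref{macro} is proved.

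\begin{lemma}\label{cone}
For every $A\ge1$ there is $\epsilon=\epsilon(A,\lambda_1)$ with the following property. Let $T$ and $|b-1|$ be small enough, let $t_*\in[-\frac34T,-\frac14T]$, and put $d=|x|-b$. Assume that
\begin{equation}\label{conehyp}
\cR\le A\Big(\frac1{\ell d}+\frac1T\Big)\quad\mbox{if}\quad|t-t_*|\le\frac T8,\ \ |x|\le R-\sigma,\ \ d\ge\ell+\frac{A|t-t_*|}\ell .
\end{equation}
Let $\bar G$ be the mean of $G$ over $I=]t_*-\epsilon\ell^2,t_*[$. Then, for some $t'\in I$,
\[
a(t')\le b+c\ell+\tfrac12\ell\log(1+\ell\bar G),
\]
where $c$ does not depend on $A$.
\end{lemma}

\textsc{Proof} Let $\tau=\lambda_1/(4T)$, $y=\tau(t-t_*)$, and $\kappa=10^{-3}$. Note that $\gamma\tau\ell=\lambda_1/(4\epsilon)$. For $\ell\le d\le1$ and $|y|\le1$, put
\[
\phi=\tau F,\qquad F=d^{1+\gamma}+d^{\frac32}-\kappa\gamma\sqrt{d^2+y^2}-\kappa y^2,\qquad\Theta=\frac\gamma d+\frac1{\sqrt d}.
\]
Since $d^\gamma\ge T^\gamma=1/e$, we have
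\[
\tfrac13\le F_d\le4,\quad|F_y|\le1,\quad F_{dd}\ge\tfrac13\Theta,\quad|F_{dy}|\le\kappa\Theta,\quad|F_{yy}|\le2\kappa\Theta .
\]
Also $|\De^2F|+|\De\Theta|\le c\Theta/\ell^2$. Since $\tau\ell\to\infty$, for small $T$ we get $\na^2\phi\ge0$, $\Psi\ge\tau^3\Theta/10$, and $\Theta\le\tau$. Multiplying $SV$ by $\tau\Theta V$ and integrating by parts, we find
\[
\int\tau\Theta|\na V|^2\le\int|SV|^2+c\int\tau^3\Theta|V|^2 .
\]
Thus \eqref{carl} gives
\begin{equation}\label{carl2}
\int e^{2\phi}\big(\tau\Theta|\na f|^2+\tau^3\Theta|f|^2\big)\le c\int e^{2\phi}|\pa_tf-\De f|^2 .
\end{equation}

Let $f$ be $\om$ multiplied by three cut-off functions. The first rises from $0$ to $1$ as $F$ goes from $3\ell$ to $4\ell$. The other two fall from $1$ to $0$ as $|t-t_*|$ goes from $T/16$ to $T/8$, and as $|x|$ goes from $R-\sigma$ to $R$. Since $F\le2d-\kappa\gamma|y|-\kappa y^2$, on the support of $f$ we have
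\begin{equation}\label{supp}
d\ge\frac32\ell+\frac{\kappa\lambda_1}{8\epsilon}\,\frac{|t-t_*|}\ell+\frac\kappa2y^2 .
\end{equation}
So, for small $\epsilon$, the last condition in \eqref{conehyp} holds there.

The terms coming from \eqref{vort} are absorbed in \eqref{carl2} if $\cR/(\tau\Theta)$ is below an absolute constant. For $|x|\le R-\sigma$, \eqref{conehyp} gives
\[
\frac\cR{\tau\Theta}\le\frac{4A}{\lambda_1}\big(\epsilon+\sqrt d\,\big).
\]
This is small enough if $\epsilon$ and $d$ are less than some $d_0(A,\lambda_1)$. On the rest of the support, $\cR$ is bounded independently of $T$ by \eqref{shell}, while $\tau\Theta\to\infty$.

Now consider the cut-off errors. On the support of $f$, we have $\cR\le T^{-2}$. So the first cut-off function contributes at most $cT^{-8}e^{8\tau\ell}$. Where the other two vary, \eqref{supp} shows that $d$ is bounded below independently of $T$. Hence $\phi\le2\tau d\le\lambda_1(|x|-1)/T$ there, if $|b-1|$ is small. By Lemma \ref{macro}, they contribute $O(T^{-4})$.

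For $t\in I$, we have $F\ge d/3-2\ell$, and so $F\ge d/6+5\ell$ when $d\ge42\ell$. If $\epsilon\le\lambda_1/24$, it follows that
\[
\int_I\int_{b+42\ell<|x|<R-\sigma}e^{\tau d/3}|\om|^2dz\le T^{-9}e^{-2\tau\ell}\le T^3\le|I| .
\]
By \eqref{bs} and \eqref{gauss},
\[
W\le2+c\ell\int_{|x|<R-\sigma}e^{2|x|/\ell}|\om|^2dx .
\]
Since $\tau/3\ge2/\ell$, the mean of $W$ over $I$ is at most $ce^{2b/\ell}(1+\ell\bar G)$. Lemma \ref{cone} is proved.

\medskip
\textsc{Proof of Proposition \ref{interior}} Let $A\ge8c_1$ be an absolute constant, to be specified at the end, and take $\epsilon$ from Lemma \ref{cone}. No constant $c$ or $c_i$ below depends on $A$. Let $T_k=16^{-k}$, with $k$ large, and let $\ell_k,\mu_k,a_k$ correspond to $T=T_k$. Put
\[
\alpha_k=a_k(-\tfrac34T_k),\qquad\beta_k=a_k(-T_{k+1}),\qquad m_k=\mu_k(-T_k,-T_{k+2}).
\]

We first compare consecutive scales. By Lemma \ref{front}(ii) for $a_k$, condition \eqref{conehyp} holds with $T=T_{k+1}$, $t_*=-\frac34T_{k+1}$, and $b=\beta_k+c_1m_k$. Here $b\to1$ and $\bar G\le T_{k+1}^{-2}$. Moreover, $k\ell_{k+1}\le m_k$, because $m_k\ge\epsilon/(ck)$. So Lemma \ref{cone} and Lemma \ref{front}(i) give
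\[
\alpha_{k+1}\le\beta_k+cm_k .
\]

By Lemma \ref{front}(i), the function $\nu_k(t)=(c_1+1)\mu_k(-T_k,t)-a_k(t)$ satisfies $\nu_k(t)-\nu_k(s)\ge\mu_k(s,t)$ for $s<t$. Its increment $n_k$ over $[-\frac34T_k,-T_{k+1}]$ obeys
\[
n_k\le\alpha_k-\alpha_{k+1}+c\int_{-T_k}^{-T_{k+2}}G\,dt+c\,\frac{T_k}{\ell_k}.
\]
The numbers $\alpha_k$ are bounded and $G$ is integrable, while $\sum T_k/\ell_k=\infty$. Hence $n_k\le cT_k/\ell_k$ for infinitely many $k$. Take a large such $k$ and drop the index. By the weak type estimate for the maximal function of the measure $d\nu$, there is $t_*\in]-T/2,-T/3[$ such that
\begin{equation}\label{good}
|a(t)-a(t_*)|+|\mu(t_*,t)|\le c\,|t-t_*|/\ell\qquad\mbox{for }|t-t_*|\le T/4 .
\end{equation}

From \eqref{good} we derive two bounds for $\cR$ in the set $|t-t_*|\le T/8$, $|x|\le R-\sigma$. Let $D=|x|-a(t_*)$, and let $c_2$ be large. Lemma \ref{front}(ii) with $t-s=\min\{\ell D/c_2,T/8\}$ gives
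\begin{equation}\label{R1}
\cR\le c\Big(\frac1{\ell D}+\frac1T\Big)\qquad\mbox{if}\quad D\ge c_2\Big(\ell+\frac{|t-t_*|}\ell\Big).
\end{equation}

For the second bound, let $\varrho=\de\ell$ with $0<\de<1$. Let $\chi$ be a cut-off function which equals $1$ in $B(x,\varrho)$ and is supported in $B(x,2\varrho)$. By the local energy inequality, $X=\|\chi u\|_2^2$ satisfies
\[
X'\le cG+c\varrho^{-\frac12}GX^{\frac12}\le cG(1+X/\varrho).
\]
Also $X\le c\varrho^2G$. By \eqref{good}, the integral of $G$ over $]t_*-3\varrho^2,t_*+\varrho^2[$ is at most $c\de\varrho$. Start from a suitable moment in the first quarter of this interval. Gronwall's lemma gives $X\le c\de\varrho$ on the remaining three quarters. For a small absolute $\de$, (B) yields
\begin{equation}\label{R2}
\cR\le c_3/\ell^2\qquad\mbox{if}\quad|t-t_*|\le\ell^2/c_3 .
\end{equation}

Now put $b=a(t_*)-N\ell$ and $N_1=2N+4c_2$, where $N\ge1$. We check that \eqref{conehyp} holds if $A$ is large in terms of $N$. If $d\ge N_1\ell$, then $D\ge d/2$ and \eqref{R1} applies. If $d\le N_1\ell$, then $|t-t_*|\le N_1\ell^2/A$ and \eqref{R2} applies. Since $\ell\bar G\le c$, Lemma \ref{cone} and \eqref{good} give
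\[
a(t_*)-c\ell\le a(t')\le a(t_*)-N\ell+c\ell .
\]
This is impossible if $N$ is a large absolute constant. That choice of $N$ determines $A$. Proposition \ref{interior} is proved.

\section{Proof of Theorems \ref{t1} and \ref{t2}}

After a translation and a scaling, Proposition \ref{boxes} applies at every point of $\Gamma\times]-1,0]$, with $r_0$ uniform on compact subsets. Taking $K=K_0$, we obtain \eqref{typeI}. The other statements follow from the next lemma.

\begin{lemma}\label{blow}
There is $\varepsilon(M)>0$ such that, under \eqref{M}, a point $z_0\in\Gamma\times]-1,0]$ is regular if either \eqref{trace} holds or
\begin{equation}\label{small3}
\liminf_{r\to0}\frac1{r^3}\int_{Q^+(z_0,r)}|v_3|^2dz<\varepsilon(M).
\end{equation}
\end{lemma}

\textsc{Proof} Assume the contrary. Then there are solutions $v^n,p^n$ satisfying \eqref{M}, with singular points $(x^n,t^n)$ at which one of the two lower limits is less than $1/n$. We may assume that it is the same limit for all $n$. Choose a radius $\rho_n$ at which the corresponding quantity is less than $1/n$. Let $r_n$ be a power of $2$ with $n^{1/4}\le\rho_n/r_n\le2n^{1/4}$, and put
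\[
u^n(x,t)=r_nv^n(x^n+r_nx,t^n+r_n^2t),\qquad q^n(x,t)=r_n^2p^n(x^n+r_nx,t^n+r_n^2t).
\]
Then either $u_1^n(\cdot,0)$ and $u_3^n(\cdot,0)$ tend to zero in $L_1$ on bounded sets, or $u^n_3\to0$ in $L_2$ on bounded sets.

The radius $\rho_n$ can be taken as small as we like. By Proposition \ref{boxes}, we may therefore assume that $u^n,q^n$ satisfy
\begin{equation}\label{unif}
Y(r)\le K^{\frac34}
\end{equation}
for $K_0\le K\le n$ and $r\le n$, with the boxes centered at any point $\bar x$ of the wall with $|\bar x|\le n$.

Subtract the mean over $B^+$ from $q^n$ and pass to a subsequence. On bounded subsets of $\R^3_+\times]-\infty,0[$, the pairs $u^n,q^n$ converge weakly in the spaces \eqref{class} to a pair $u,q$. By the bound on $\pa_tu^n$, we also have $u^n\to u$ strongly in $L_3$, and $u^n(\cdot,t)\rightharpoonup u(\cdot,t)$ in $L_2$ for every $t\le0$. The limit is a suitable weak solution. It vanishes on the wall and satisfies \eqref{unif} for all dyadic $K\ge K_0$ and $r$ and for all $\bar x$. We claim that
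\begin{equation}\label{zero}
u=0\qquad\mbox{for }0<x_3<1,\ -1<t<0 .
\end{equation}

In the case \eqref{small3}, $u_3=0$. So \eqref{key} holds for $u$ with $M=0$ and $I_\cC=0$. Taking $K$ comparable to $1/\de$, we get
\[
\int_{-1}^0\int_\cC|u|^2dz\le c\de K^{\frac34}\le c\de^{\frac14}
\]
for any fixed unit cube $\cC$ of the grid on the wall. Letting $\de\to0$ gives \eqref{zero}.

In the case \eqref{trace}, $u_1(\cdot,0)=u_3(\cdot,0)=0$. Since $\dv u=0$, the function $u_2(\cdot,0)$ does not depend on $x_2$. By \eqref{unif},
\[
2K\int_0^r\int_{-r}^r|u_2(\cdot,0)|^2dx_1dx_3\le K^{\frac34}.
\]
Letting $K\to\infty$, we see that $u(\cdot,0)=0$.

Next we show that, for some $\de>0$,
\begin{equation}\label{far}
|u(x,t)|\le\frac1{\de x_3}\qquad\mbox{if}\quad-\de x_3^2<t<0 .
\end{equation}
Otherwise there are points $(x^j,t^j)$ with $t^j/(x_3^j)^2\to0$ at which $x_3|u|\to\infty$. Translate along the wall and rescale so that $x^j$ becomes $i_3=(0,0,1)$. By \eqref{unif}, a subsequence of the resulting solutions converges as above to a suitable weak solution in $Q((i_3,0),1/2)$ which vanishes at $t=0$. By Proposition \ref{interior}, this limit is regular at $(i_3,0)$. By the strong convergence in $L_3$, the conditions of (B) hold for all large $j$ in a fixed cylinder $Q((i_3,0),\varrho)$, with a fixed $Z$. So the rescaled solutions are uniformly bounded near $(i_3,0)$. This contradiction proves \eqref{far}.

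By \eqref{far}, $u$ and its spatial derivatives are bounded in $\{x_3>h\}\times]-1,0[$ for large $h$. There the vorticity is bounded, vanishes at $t=0$, and satisfies
\[
|\pa_t\om-\De\om|\le C(|\om|+|\na\om|).
\]
The backward uniqueness theorem in a half space \cite[Section 5]{ESS} gives $\om=0$ on this set.

By (A), for a.a. $t\in]-1,0[$ all points of $\R^3_+\times\{t\}$ are regular. For such $t$, the set where all spatial derivatives of $\om(\cdot,t)$ vanish is nonempty and closed in $\R^3_+$. It is open by (C). So $\om(\cdot,t)=0$, and $u(\cdot,t)$ is harmonic in $\R^3_+$. It vanishes on the wall and satisfies $\int_{B^+(r)}|u|^2\le c(M)r$. Odd reflection and the mean value theorem give $u(\cdot,t)=0$. This proves \eqref{zero}.

Now fix $K=K_0$. By \eqref{zero}, the strong convergence in $L_3$, the bound on $q^n$, and \eqref{lei}, the quantity $E(1/2)$ for $u^n$ tends to zero. Lemma \ref{pressure} then shows that, for dyadic $r\le1/32$,
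\[
\limsup_{n\to\infty}\big(E(r)+P(r)\big)\le c(M)r^{\frac16}.
\]
By the embedding theorems, for a small fixed $r$ and large $n$,
\begin{equation}\label{eps}
\frac1{r^2}\int_{Q^+(r)}\Big(|u^n|^3+|q^n-[q^n]_{B^+(r)}|^{\frac32}\Big)dz<\varepsilon_1 .
\end{equation}
Here $\varepsilon_1$ is the absolute constant of Seregin's boundary criterion, see \cite[Lemma 3.1]{S} and \cite{SSh}. According to it, \eqref{eps} implies that $u^n$ is H\"older continuous in the closure of $Q^+(r/2)$. If $t^n<0$, the strict inequality persists under a small shift of the cylinder forward in time. Thus $(x^n,t^n)$ is regular, contrary to our assumption. Lemma \ref{blow} is proved.

\medskip
The first part of Theorem \ref{t1} is contained in the lemma. Under \eqref{simple}, weak continuity gives $v_3(\cdot,t_0)\in L_3(B^+)$. By H\"older's inequality and the absolute continuity of the integral, the limit in \eqref{trace} is then zero at every $x_0\in\Gamma$. Theorem \ref{t1} is proved.

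Finally, suppose that $\Gamma\times\{t_0\}$ contains $N$ singular points. For small $r$, the half balls of radius $r$ around them are disjoint. Since \eqref{small3} fails at each of these points, \eqref{M} gives
\[
\tfrac12N\varepsilon(M)r^3\le cM^2(Nr^3)^{\frac13}r^2 .
\]
Hence $N\le c(M)$. Theorem \ref{t2} is proved.

\section{Application to the initial boundary value problem in a half space}

Let $v$ be a Leray-Hopf solution of the Navier-Stokes equations in $Q_T=\R^3_+\times]0,T[$ with the no-slip condition. Suppose that $v$ is a strong solution before the moment $T$, that is, $\na v\in L_{2,\infty}(Q_{T'})$ for every $T'<T$.

\begin{theorem}\label{t3}
If $v_3\in L_{3,\infty}(Q_T)$ and $v_1(\cdot,T)\in L_3(\R^3_+)$, then there is $h>0$ such that $v$ is bounded in $\{0<x_3<h\}\times]T-h,T[$.
\end{theorem}

\textsc{Proof} By the linear theory, see \cite[Section 5]{S}, there is a pressure $p$ such that $\pa_tv$, $\na^2v$, and $\na p$ belong to $L_{\frac98,\frac32}(\R^3_+\times]T/2,T[)$. A strong solution satisfies the local energy identity. So $v,p$ is a suitable weak solution in every half cylinder $Q^+((x_0,T),r)$, where $x_0$ lies on the wall and $r^2=T/2$. By Theorem \ref{t1}, all the points $(x_0,T)$ are regular.

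Since $v\in L_3(Q_T)$ and $\na p\in L_{\frac98,\frac32}$, condition \eqref{eps} holds for $v,p$ in these half cylinders when $|x_0|$ is large. This gives a uniform bound for $v$ in $Q^+((x_0,T),r/2)$ for such $x_0$. The remaining part of the wall is compact and is covered by finitely many neighborhoods in which $v$ is bounded. Theorem \ref{t3} is proved.

\end{document}
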